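\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newcommand{\E}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\BR}{\operatorname{BR}}

\title{Near-Optimal Dominant-Strategy Auctions for Correlated Bidders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study revenue maximization by dominant-strategy auctions when the bidders' values are arbitrarily correlated and the prior is given by an oracle. For a single item the problem goes back to Ronen (2001), and the best guarantee we know of is $\mathrm e/(\mathrm e+1)\approx 0.731$. We give a randomized auction that earns a $1-\epsilon$ fraction of the optimal revenue. It is exactly truthful in expectation, individually rational and feasible. For $n$ bidders with at most $k$ possible values each, it runs in time $(nk)^{\poly(\log k,1/\epsilon)}$. This is a polynomial-time approximation scheme (PTAS) for every fixed $k$, and a quasi-polynomial one (QPTAS) in general. We also obtain a PTAS for selling any number of items to any number of additive bidders with a bounded number of types each, which appears to be new even for independent bidders. Our approach resembles the treatment of approximate best responses in robust Stackelberg equilibria by Gan, Han, Wu and Xu. We keep the incentive constraints exact and enforce supply through prices. The analysis tolerates arbitrary $\delta$-best responses to these prices, so a near-optimal auction can be evaluated at one bid profile by reading the prior only near that profile.
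\end{abstract}

\section{Introduction}
Selling one item to $n$ bidders is the basic problem of auction design. The value profile $t=(t_1,\dots,t_n)$ is drawn from a prior $f$. On reports $t$, bidder $i$ wins with probability $x_i(t)\ge0$ and pays $p_i(t)\ge0$. The optimal dominant-strategy auction solves the linear program
\begin{equation}\label{eq:intro}
\begin{aligned}
\max\ & \textstyle\sum_t f(t)\sum_i p_i(t)\\
\text{s.t. }\ & \textstyle\sum_i x_i(t)\le 1 &&\forall t,\\
& t_ix_i(t)-p_i(t)\ \ge\ \max\{0,\ t_ix_i(t_i',t_{-i})-p_i(t_i',t_{-i})\} &&\forall i,t,t_i'.
\end{aligned}
\end{equation}
Myerson~\cite{myerson} solved it for independent values. For correlated values no comparable description is known, and with $k$ values per bidder the program has more than $k^n$ variables.

An auctioneer, however, needs the solution only at the profile that is reported. Ronen~\cite{ronen} and Ronen and Saberi~\cite{rs} therefore asked what fraction of the optimal revenue can be earned by an auction that queries the prior and computes its outcome efficiently. The known guarantees come from \emph{lookahead} auctions, which sell optimally to the few highest bidders. Their ratio rose from $1/2$ \cite{ronen} to nearly $2/3$ \cite{dfk} and then to nearly $\mathrm e/(\mathrm e+1)$ \cite{chlw}, which is the limit of the method \cite{du}. Can an efficient auction get arbitrarily close to the optimum? Can it do so with several items?

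The difficulty is consistency. Truthfulness ties the outcome at $t$ to the outcomes at profiles that differ in one bid. Supply ties these to the other bidders' outcomes, and the dependencies spread over the whole type space. Solving \eqref{eq:intro} for an empirical distribution does not help, since polynomially many samples may never contain two profiles that differ in a single bid.

\subsection{Our Contributions}
Our main result (Theorem~\ref{thm:auction}) is a $(1-\epsilon)$-optimal single-item auction for every prior, with running time $(nk)^{\poly(\log k,1/\epsilon)}$. No constraint of \eqref{eq:intro} is relaxed, and we assume nothing about the range of the values or the probabilities. This answers the first question in polynomial time for every fixed $k$, and in quasi-polynomial time for all $k$. In particular, no ratio below $1$ requires exponentially many queries. We do not obtain time polynomial in $n$ and $k$ together.

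The same theorem gives a PTAS for many items and additive bidders when each bidder has a bounded number of types. This covers, for example, a fixed number of items with bounded integer values and any number of non-identical bidders. Both results extend to interdependent values (Corollary~\ref{cor:idv}).

Our approach has parallels with the work of Gan, Han, Wu and Xu~\cite{ghwx} on robust Stackelberg equilibria. They judge a leader's commitment by the \emph{worst} $\delta$-best response of the follower, and they bound the cost of this pessimism. Their QPTAS applies sparse sampling only to the leader's payoffs and imposes the follower's constraints exactly. Both principles have counterparts in our construction. An auction is assembled from exactly truthful \emph{offers}, each made to one bidder at one profile of the others' bids. A leader prices the item at every profile, and a follower responds by buying cheap offers. An exact best response would require a search over exponentially many offers, whereas a $\delta$-best response can be recognized locally. We show that it does not matter which $\delta$-best responses are used (Proposition~\ref{prop:robust}), and we maintain the prices by sampling. The result is a local algorithm for packing programs whose exponent does not depend on how many offers compete for a resource (Theorem~\ref{thm:packing}). This is what keeps $n$ out of the exponent.

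\subsection{Related Work}
The closest work is that of Dobzinski, Fu and Kleinberg~\cite{dfk}. They find the optimal randomized auction in time polynomial in the size of the \emph{joint} support, and use this to implement lookahead auctions in the oracle model. Chen, Hu, Lu and Wang~\cite{chlw} improved the analysis, and Dobzinski and Uziely~\cite{du} proved the matching limit. The hardness results we know of concern restricted auctions. Deterministic polynomial-time ascending auctions cannot beat $3/4$ \cite{rs}. Papadimitriou and Pierrakos~\cite{pp} show that the best deterministic auction for three bidders is NP-hard to approximate within some constant. They view auctions as packings of axis-parallel segments, and Proposition~\ref{prop:packing} is a fractional, multi-item form of this view. All these papers require ex-post individual rationality, as we do, so the full surplus extraction of \cite{cm} does not apply.

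With several items and independent additive bidders whose types are listed explicitly, the optimal \emph{Bayesian} incentive compatible auction is computable in polynomial time \cite{cdw}. That method optimizes over interim allocations, which do not express dominant-strategy constraints, and the two optima can differ \cite{yao17}. Results for dominant strategies include constant-factor approximations for independent items \cite{yao15}, approximation schemes under symmetry or hazard-rate assumptions \cite{dw,ch}, and exact solutions of special cases \cite{yao17,om}. The QPTAS of \cite{kmssw} concerns a single buyer with exponentially many types, a regime complementary to ours.

Our packing algorithm uses several known ideas. Exponential prices and multiplicative growth come from \cite{ln,gk,young}, and the proof of Proposition~\ref{prop:robust} follows their analysis. Random price updates appear in \cite{grk,ky}, and the separation of weight scales follows \cite{gp}. Simulating the distributed algorithm of \cite{kmw} by the method of Parnas and Ron~\cite{pr} gives a local computation algorithm \cite{rtvx}, but with the logarithm of the degree in the exponent. Polynomial dependence on the degree is known for matchings \cite{yyi,kmnt}. From Kapralov et al.~\cite{kmnt} we take the idea of testing sampled neighbors level by level and stopping early. Local computation has been used in mechanism design to find one agent's outcome from a few other agents' reports \cite{hmv}. Here locality is in the space of bid profiles.

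\section{Preliminaries}
\paragraph{Auctions.}
There are $n\ge2$ bidders and $m$ items. Bidder $i$ has an explicitly listed set $T_i$ of at most $k$ types, where $k\ge 2$. A type $\theta$ has additive values $v(\theta)\in\mathbb R_+^m$. In the \emph{single-item model}, $m=1$ and a type is identified with its value. The profile $t$ is drawn from an arbitrary distribution $f$ on $T=\prod_iT_i$. An auction assigns allocation probabilities $x_i(t)\in\mathbb R_+^m$ and an expected payment $p_i(t)\ge0$ to each bidder.

\begin{definition}[Dominant-Strategy Auction]
Let $\mathcal C_i$ be the cone of pairs $x:T_i\to\mathbb R_+^m$, $p:T_i\to\mathbb R_+$ with
\[
v(\theta)\cdot x(\theta)-p(\theta)\ \ge\ \max\{0,\ v(\theta)\cdot x(\theta')-p(\theta')\}\qquad\text{for all }\theta,\theta'\in T_i .
\]
An auction is a \emph{dominant-strategy auction} if $(x_i(\cdot,t_{-i}),p_i(\cdot,t_{-i}))\in\mathcal C_i$ for all $i$ and $t_{-i}$, and $\sum_ix_{ij}(t)\le1$ for all $t\in T$ and all items $j$. The largest expected revenue of such an auction is $\OPT$.
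\end{definition}
Utilities are in expectation over the auction's coins only. Charging a bidder in proportion to her reported value for the realized bundle makes individual rationality hold for every outcome of the coins.

\paragraph{The Oracle Model.}
An oracle returns $f(t)$ for a queried profile $t$. By the chain rule, it can be simulated by $n$ queries for the distribution of one bidder given the types of some others. Appendix~\ref{app:weights} discusses a weaker oracle. Values and oracle answers are rational. Our running times omit a factor polynomial in their bit length, and a coin with rational bias counts as one step. The running time of an auction is the worst-case time to compute its outcome at one reported profile.

\paragraph{Packing Programs.}
A packing program has finitely many \emph{offers} $e$ and \emph{resources} $r$, weights $w_e>0$, and coefficients $a_{re}\in[0,1]$. Its value is
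\[
\val=\max\Big\{\sum_ew_ey_e:\ y\ge0,\ \ \sum_ea_{re}y_e\le1\ \text{ for all } r\Big\}.
\]
The sum $L_r=\sum_ea_{re}y_e$ is the \emph{load} of $r$. We say that $e$ \emph{uses} $r$, and write $e\sim r$, if $a_{re}>0$. The program has \emph{parameters} $(d,D,\kappa)$, all positive integers, if each offer uses between $1$ and $d$ resources, each resource is used by at most $D$ offers, and each nonzero coefficient is at least $1/\kappa$. A \emph{unit program} has all weights equal to $1$. A \emph{local query} returns either the weight and nonzero coefficients of an offer, or the list of offers that use a resource.

\begin{example}[Two Values]
Let $m=1$ and $T_i=\{1,2\}$, so that the profiles are the vertices of a hypercube. Fix $t_{-i}$. Asking bidder $i$ for a price of $2$ uses the item at the vertex $(2,t_{-i})$. Asking for a price of $1$ uses it at both ends of an edge. An optimal auction is thus a maximum-weight fractional matching in the hypercube with loops, and the auctioneer must find its restriction to one vertex.
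\end{example}

\section{Analytic Properties of Optimal Auctions}\label{sec:analytic}

\subsection{Auctions as Packings of Truthful Offers}
We first absorb the incentive constraints into the variables. A \emph{catalog} for bidder $i$ is a finite set $G_i\subseteq\mathcal C_i$ with two properties. The largest allocation entry of each member is $1$. For each $(x,p)\in\mathcal C_i$, some nonnegative combination of members equals $(x,p')$ with $p'\ge p$.

Given catalogs, create a resource $(t,j)$ for every profile $t$ and item $j$. Create an offer $e=(i,t_{-i},g)$ for every $i$, $t_{-i}$ and $g=(x^g,p^g)\in G_i$. Its coefficient at the resource $((\theta,t_{-i}),j)$ is $x^g_j(\theta)$, its other coefficients are zero, and its weight is
\[
w_e=\sum_{\theta\in T_i}f(\theta,t_{-i})\,p^g(\theta).
\]
Offers of weight zero are deleted.

\begin{proposition}\label{prop:packing}
This program has value $\OPT$. Every feasible $y$ defines a dominant-strategy auction with revenue $\sum_ew_ey_e$, namely
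\begin{equation}\label{eq:auction}
(x_i(t),p_i(t))=\sum_{g\in G_i}y_{(i,t_{-i},g)}\,\big(x^g(t_i),p^g(t_i)\big).
\end{equation}
Moreover, catalogs with the following parameters can be listed in time $\poly(D)$.
\begin{enumerate}
\item In the single-item model, $d=k$, $D=nk$ and $\kappa=1$.
\item For $m$ items with values in $\{0,1,\dots,H\}$, $d=k^2+1$, $D=n(km)^{O(k^2)}$ and $\kappa=(k^2H)^{k^2}$.
\end{enumerate}
\end{proposition}
The proof is in Appendix~\ref{app:packing}. Note that $n$ affects only $D$. Note also that \eqref{eq:auction} is truthful for every $y\ge0$, so approximating $y$ cannot harm incentives.

\subsection{The Price of Robustness: Packing with $\delta$-Best Responses}
Consider a unit program with parameters $(d,D,K)$. Fix $\delta\le1/20$ such that $1/\delta$ is an integer. Under prices $\pi_r\ge1$, offer $e$ has \emph{cost} $c_e=\sum_ra_{re}\pi_r$. The multiplicative analog of the response set of \cite{ghwx} is
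\[
\BR_\delta(\pi)=\big\{e:\ c_e<(1+\delta)\min\nolimits_{e'}c_{e'}\big\}.
\]
The minimum is a global quantity, but the slack lets us replace it by a schedule fixed in advance. Put
\[
h=\big\lceil\log_{1+\delta}(dK/\delta)\big\rceil,\qquad q=h/\delta^2,\qquad \tau_\ell=(1+\delta)^\ell/K .
\]

\begin{definition}[$\delta$-Run]
A \emph{$\delta$-run} is a finite random process that starts from $y=0$ and $\pi=1$ and raises offers and prices in phases $\ell=1,\dots,q$. Raising $y_e$ by $z$ \emph{spends} $zc_e$, at the current prices. We require:
\begin{enumerate}
\item[(R1)] In phase $\ell$, only offers with $c_e<\tau_\ell$ are raised.
\item[(R2)] At the end of phase $\ell$, every offer has $c_e\ge\tau_\ell$.
\item[(R3)] In each phase, the expected growth of $\sum_r\pi_r$ is at most $\delta(1+\delta)q$ times the expected spending.
\end{enumerate}
\end{definition}
All costs are at least $\tau_{\ell-1}$ during phase $\ell$, so every raised offer lies in $\BR_\delta(\pi)$. The definition does not say which of these offers are raised, in what order, or by how much.

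\begin{proposition}\label{prop:robust}
Every $\delta$-run ends with $\E\sum_ey_e\ge(1-3\delta)\,\val$.
\end{proposition}
\begin{proof}
Let $V_\ell$ be the expected growth of $\sum_ey_e$ in phase $\ell$. Let $Y_\ell$ be the value of $\sum_r(\pi_r-1)$ at the end of that phase. By (R1) and (R3),
\[
\E Y_\ell\le\delta(1+\delta)q\sum_{\ell'\le\ell}\tau_{\ell'}V_{\ell'} .
\]
For $\ell\ge h$ we have $d\le\delta\tau_\ell$. So (R2) gives $\sum_ra_{re}(\pi_r-1)\ge\tau_\ell-d\ge(1-\delta)\tau_\ell$ for every $e$. By weak duality, $Y_\ell\ge(1-\delta)\tau_\ell\,\val$. Combine the two bounds, divide by $\tau_\ell$, and sum over $\ell=h,\dots,q$. Since $\sum_{\ell\ge\ell'}\tau_{\ell'}/\tau_\ell\le(1+\delta)/\delta$, we get
\[
(1-\delta)(q-h)\,\val\le(1+\delta)^2q\sum_{\ell'}V_{\ell'} .
\]
As $q-h=(1-\delta^2)q$, it follows that $\sum_{\ell'}V_{\ell'}\ge\frac{(1-\delta)^2}{1+\delta}\val\ge(1-3\delta)\,\val$.
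\end{proof}

\section{Computational Complexity of Near-Optimal Auctions}\label{sec:comp}

\subsection{A Local Approximation Scheme for Packing}
We now construct a $\delta$-run that is nearly feasible and can be evaluated one coordinate at a time.

\begin{theorem}\label{thm:packing}
For every $\epsilon\in(0,1)$ there is a randomized algorithm with the following guarantee. On a packing program with parameters $(d,D,\kappa)$, its coins determine a vector $y$ that is always feasible and satisfies $\E\sum_ew_ey_e\ge(1-\epsilon)\,\val$. Given an offer $e$, it computes $y_e$ with
\[
(2D)^{\poly(\log(2d\kappa),\,1/\epsilon)}
\]
steps and local queries in the worst case.
\end{theorem}

We first describe the idea. Cheap offers grow geometrically, so a phase needs a number of rounds proportional to $\log D$. If each price update examined all $D$ offers on a resource, a recursive evaluation would cost $D^{\Omega(\log D)}$. We instead raise a price when a random sample of these offers contains one that is still growing. The sample can be large, but typically most of its members stopped long ago and are cheap to dismiss. When too many members survive an early round, we raise the price without testing further. This rule bounds the recursion, and the extra price increases can be charged to the spending in that early round.

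\medskip
\noindent\textit{Proof of Theorem~\ref{thm:packing}.}\quad
Let $\delta=1/\lceil20/\epsilon\rceil$. The following lemma, proved in Appendix~\ref{app:weights}, removes the weights.

\begin{lemma}\label{lem:weights}
Let $K=\kappa(2d\kappa/\delta)^{1/\delta}$. Suppose that for unit programs with parameters $(d,D,K)$ we can produce feasible solutions of expected value at least $\alpha\,\val$. Then for programs with parameters $(d,D,\kappa)$ we can produce feasible solutions of expected value at least $(1-\delta)^2\alpha\,\val$. One coordinate requires at most $dD+1$ coordinates of solutions to unit programs. A local query to one of these unit programs requires $O(D)$ local queries to the original program.
\end{lemma}

From now on the program is a unit program with parameters $(d,D,K)$, and $h,q,\tau_\ell$ are as above. Set
\[
\gamma=\frac{\delta}{3q},\qquad z_s=\frac\gamma D(1+\gamma)^s,\qquad S=\big\lceil\log_{1+\gamma}(KD/\gamma)\big\rceil+q .
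\]
Set also $C_0=1$ and $C_u=4^u/\delta$ for $u\ge1$. Algorithm~\ref{alg} defines the solution. It is never executed in full.

\begin{algorithm}[ht]
\caption{\textsc{Packing with Sampled Prices}}\label{alg}
Set $y=0$ and $N_r=0$ for all $r$. Throughout, $\pi_r=(1+\delta)^{N_r}$\;
\For{each phase $\ell=1,\dots,q$}{
\For{each round $s=0,\dots,S-1$}{
Let $A_s=\{e: c_e<\tau_\ell\}$ be the \emph{active} offers. Add $z_s$ to $y_e$ for each $e\in A_s$\;
For each $r$, draw a fresh set $U_{r,s}$ that contains each offer $e$, active or not, independently with probability $\min\{1,qa_{re}z_s\}$\;
Call $r$ \emph{hit} if $|U_{r,s}\cap A_{s-u}|\ge C_u$ for some $u\in\{0,\dots,s\}$\;
Add $1$ to $N_r$ for each hit $r$ with $N_r<q$\;
}}
Call $r$ \emph{overloaded} if $L_r>1+5\delta$\;
\Return $\hat y$, where $\hat y_e=0$ if $e$ uses an overloaded resource and $\hat y_e=y_e/(1+5\delta)$ otherwise\;
\end{algorithm}

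The output is feasible by construction. We will use two simple facts. Costs never fall, so $A_0\supseteq A_1\supseteq\cdots$ within a phase. If $N_r=q$, then every $e\sim r$ has $c_e\ge(1+\delta)^q/K=\tau_q$ and is never active again. Within a phase, write
\[
\mu_{r,s}=qz_s\sum_{e\in A_s}a_{re},
\]
so that round $s$ adds $\mu_{r,s}/q$ to the load of $r$. This number is determined by the samples of earlier rounds.

\begin{lemma}\label{lem:run}
The loop of Algorithm~\ref{alg} is a $\delta$-run. At its end, $\E N_r\le2q\,\E L_r$ for every $r$.
\end{lemma}
\begin{proof}
(R1) is immediate. Suppose that $c_e<\tau_\ell$ at the end of phase $\ell$. Then $e$ was active throughout the phase. In the last $q$ rounds $z_s\ge K$, so $e\in U_{r,s}$ for every $r\sim e$. Each such $r$ was therefore hit $q$ times. Hence $N_r=q$ and $c_e\ge\tau_q$, a contradiction. This proves (R2).

For (R3), condition on the history before round $s$. It determines $A_0,\dots,A_s$ and is independent of $U_{r,s}$. The conditional expectation of $|U_{r,s}\cap A_{s-u}|$ is at most $(1+\gamma)^u\mu_{r,s-u}$. By Markov's inequality,
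\begin{equation}\label{eq:hit}
\Pr[r\text{ is hit in round }s\mid\text{history}]\le\sum_{u=0}^s\frac{(1+\gamma)^u}{C_u}\,\mu_{r,s-u}.
\end{equation}
Let $\pi_{r,s}$ be the price at the start of round $s$. A hit adds at most $\delta\pi_{r,s}$ to it, and $\pi_{r,s}\le(1+\delta)^u\pi_{r,s-u}$. We have $(1+\gamma)(1+\delta)\le2$ and $\sum_{u\ge0}2^u/C_u=1+\delta$. So the expected growth of $\pi_r$ in the phase is at most
\[
\delta\,\E\sum_s\sum_{u\le s}\frac{2^u}{C_u}\mu_{r,s-u}\pi_{r,s-u}\ \le\ \delta(1+\delta)\,\E\sum_s\mu_{r,s}\pi_{r,s}.
\]
Since $\sum_r\mu_{r,s}\pi_{r,s}$ is $q$ times the spending in round $s$, (R3) follows. Finally, summing \eqref{eq:hit} over all rounds of all phases gives $\E N_r\le(1+\delta)q\,\E L_r$.
\end{proof}

Some resources may be overloaded because their samples were unlucky. There can be far more resources than the value of the program, so a small failure probability for each one is not enough. We need a bound relative to its expected load.

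\begin{lemma}\label{lem:overload}
At the end of the loop, $\E\big[L_r\one\{L_r>1+5\delta\}\big]\le\frac{\delta}{dK}\,\E L_r$ for every $r$.
\end{lemma}
\begin{proof}
Fix $r$ and drop it from the notation. We have $z_s=\gamma/D+\gamma\sum_{s'<s}z_{s'}$, and an offer in $A_s$ has already received all of $z_0,\dots,z_{s-1}$. A round that starts at load $L$ therefore has
\begin{equation}\label{eq:growth}
\mu/q\le\gamma(1+L).
\end{equation}
Let $\tilde\mu=\min\{\mu,\delta\}$, and let $\lambda$ be the sum of $\tilde\mu/q$ over all rounds so far, in all phases. We claim that
\begin{equation}\label{eq:lambda}
\lambda\ge\min\{L,2\}\qquad\text{and}\qquad L\le\exp(\lambda).
\end{equation}
For the first inequality, \eqref{eq:growth} shows that a round starting at $L\le2$ has $\mu\le3q\gamma=\delta$, so it adds the same amount to $\lambda$ and to $L$. For the second, \eqref{eq:growth} shows that each round adds at most $\min\{\mu/q,\gamma\}\le\tilde\mu/q$ to $\ln(1+L)$.

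Consider a round with $\mu>0$. Then $N<q$. The sample contains an active offer with conditional probability at least $1-\exp(-\mu)\ge(1-\delta)\tilde\mu$, and in that case $N$ increases. In expectation, the round thus multiplies $(1-\delta)^N$ by at most $1-\delta(1-\delta)\tilde\mu$. This bound is trivial when $\mu=0$. Hence
\[
Z=\exp\big(\delta(1-\delta)q\lambda\big)\,(1-\delta)^N
\]
is a supermartingale that starts at $1$. Since $Z<1$ requires $N\ge1$, Lemma~\ref{lem:run} gives, at the end of the loop,
\begin{equation}\label{eq:Z}
\E(Z-1)_+\le\E(1-Z)_+\le\E N\le2q\,\E L .
\end{equation}

Now suppose $L>1+5\delta$. By \eqref{eq:lambda}, $\lambda\ge1+5\delta$, and so $(1-2\delta)\lambda\ge1+\delta$. Using $N\le q$ and $\ln(1-\delta)\ge-\delta(1+\delta)$, we get
\[
\ln Z\ge\delta q\big((1-\delta)\lambda-(1+\delta)\big)\ge\delta^2q\lambda=h\lambda .
\]
By \eqref{eq:lambda} again, $Z-1\ge Z/2\ge\exp(h-1)L/2$. Together with \eqref{eq:Z}, this shows
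\[
\E\big[L\one\{L>1+5\delta\}\big]\le4q\exp(1-h)\,\E L .
\]
Finally, $q=h/\delta^2$, $h\le\exp(h/2)$ and $h\ge20\ln(dK/\delta)$. Therefore $4q\exp(1-h)\le11\delta^{-2}\big(\frac{\delta}{dK}\big)^{10}\le\frac{\delta}{dK}$.
\end{proof}

The offers that use $r$ have total mass $\sum_{e\sim r}y_e\le KL_r$. By Lemma~\ref{lem:overload}, the expected mass that is set to zero is at most $(\delta/d)\sum_r\E L_r\le\delta\,\E\sum_ey_e$. Proposition~\ref{prop:robust} now yields
\begin{equation}\label{eq:value}
\E\sum_e\hat y_e\ge\frac{(1-\delta)(1-3\delta)}{1+5\delta}\,\val\ge(1-9\delta)\,\val .
\end{equation}
It remains to evaluate $\hat y$ locally.

\begin{lemma}\label{lem:local}
One coordinate of $\hat y$ can be computed with $(2D)^{\poly(\log(2dK),1/\delta)}$ steps and local queries.
\end{lemma}
\begin{proof}
Each sample is drawn when first needed and is then stored. We define a recursive procedure $\textsc{Count}(r,\ell,s)$ that returns $N_r$ after $s$ rounds of phase $\ell$. It returns $0$ for $(\ell,s)=(1,0)$, and we identify $(\ell+1,0)$ with $(\ell,S)$. Testing whether $e\in A_s$ takes at most $d$ calls $\textsc{Count}(\cdot,\ell,s)$.

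To compute $\textsc{Count}(r,\ell,s+1)$, call $\textsc{Count}(r,\ell,s)$ and decide as follows whether $r$ is hit in round $s$. Compute $U_{r,s}\cap A_{s'}$ for $s'=0,1,\dots,s$ in this order, and stop with a hit as soon as this set has at least $C_{s-s'}$ members. For $s'=0$ we test at most $D$ offers. For $s'\ge1$ we test only the members of $U_{r,s}\cap A_{s'-1}$, because the active sets are nested. There are fewer than $C_{s-s'+1}$ of them, since we have not stopped.

Let $B(s)$ be the largest total number of calls generated by $\textsc{Count}(\cdot,\ell,s)$, including itself. Then
\[
B(s+1)\le1+B(s)+dD\,B(0)+\frac{4d}\delta\sum_{u=0}^{s-1}4^uB(s-u).
\]
Let $\beta=12d/\delta$. By induction, $B(s)\le D\beta^sB(0)$. Indeed, $4/\beta\le1/2$, so the right-hand side is at most $D\beta^sB(0)\,(2+d+8d/\delta)\le D\beta^{s+1}B(0)$. Each phase thus multiplies the number of calls by at most $D\beta^S$, and no call generates more than $(D\beta^S)^q$ calls. We have $q=O(\delta^{-3}\log(dK/\delta))$ and $S=O((q/\delta)\log(KDq/\delta))$. Hence
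\[
\log\big((D\beta^S)^q\big)\le\log(2D)\cdot\poly(\log(2dK),1/\delta).
\]
Apart from recursion, a call takes $\poly(d,D,S)$ steps. To compute $\hat y_e$ we need $y_{e'}$ for the at most $dD$ offers $e'$ that share a resource with $e$. Each of these takes $qS$ activity tests.
\end{proof}

By \eqref{eq:value} and Lemma~\ref{lem:weights}, the approximation ratio is at least $(1-\delta)^2(1-9\delta)\ge1-\epsilon$. Since $\log K=O(\delta^{-1}\log(2d\kappa/\delta))$, Lemma~\ref{lem:local} gives the running time. \qed

\subsection{Approximation Schemes for Auctions}

\begin{theorem}\label{thm:auction}
For every $\epsilon\in(0,1)$ there is a randomized dominant-strategy auction in the oracle model that earns at least $(1-\epsilon)\OPT$ under every prior. Its running time is
\begin{enumerate}
\item $(nk)^{\poly(\log k,\,1/\epsilon)}$ in the single-item model;
\item $(nm)^{\poly(k,\,\log\min\{H,nm\},\,1/\epsilon)}$ for $m$ items with values in $\{0,1,\dots,H\}$.
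\end{enumerate}
\end{theorem}
Part 2 is a PTAS when $k$ and $H$ are bounded. It is a QPTAS for arbitrary rational values when $k$ is polylogarithmic in $nm$.

\begin{proof}
Apply Theorem~\ref{thm:packing} to the program of Proposition~\ref{prop:packing}. A local query takes $\poly(D,k)$ steps and oracle calls. On reports $t$, compute $y_e$ for the at most $D$ offers $(i,t_{-i},g)$, using the same coins for all of them. Then allocate each item and charge according to \eqref{eq:auction}.

Drawing coins on demand gives the same distribution of outcomes as drawing all of them before the bids arrive. For every outcome of the coins, $y$ is feasible and does not depend on the bids, so \eqref{eq:auction} is a dominant-strategy auction. The same is then true of the mixture, whose revenue is $\E\sum_ew_ey_e\ge(1-\epsilon)\OPT$. Substituting the parameters proves Part 1, and Part 2 with $\log H$ in the exponent.

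To replace $\log H$ by $\log(nm)$, set all coefficients smaller than $\epsilon/(2D)$ to zero. This does not lower the value, and it allows $\kappa=\lceil2D/\epsilon\rceil$. Every offer keeps a coefficient equal to $1$, so a feasible solution of the new program has $y_e\le1$. Its loads in the original program are therefore at most $1+\epsilon/2$. Solve the new program with accuracy $\epsilon/2$ and divide by $1+\epsilon/2$.
\end{proof}

We close with two consequences, proved in Appendix~\ref{app:cor}. In the first, values are \emph{interdependent}: bidder $i$'s values are a function $v_i(t)$ of all the types, given by an oracle. Truthfulness is then required \emph{ex post}, that is, at every profile at which the others report truthfully.

\begin{corollary}\label{cor:idv}
Theorem~\ref{thm:auction} holds for interdependent values, with ex-post truthful auctions in place of dominant-strategy auctions. In Part 1 we assume that $v_i(t)$ is strictly increasing in $t_i$. The objective may be either revenue or expected welfare.
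\end{corollary}

The second protects the seller against slightly suboptimal bidders. It uses the mixing argument by which \cite{ghwx} bound the cost of robustness.

\begin{corollary}\label{cor:margin}
In the single-item model with integer values, there is a dominant-strategy auction with the same running time and revenue at least $(1-2\epsilon)\OPT$ in which every misreport loses at least $\epsilon/(2nk)$, whatever the others bid.
\end{corollary}

\section{Conclusion}
A near-optimal dominant-strategy auction for correlated bidders can be run after reading a small part of the prior. For one item, this takes polynomial time when the number of values per bidder is fixed, and quasi-polynomial time in general. The exponents are large, and we have not optimized them.

Two questions remain. The first is whether the single-item problem has a scheme that is polynomial in both $n$ and $k$. Removing the dependence on $d$ from the exponent of Theorem~\ref{thm:packing} would give one. The second is whether the multi-item problem has a QPTAS when each bidder has polynomially many types. Our catalogs are exponentially large in that case.

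\appendix
\section{Omitted Proofs in Section~\ref{sec:analytic}}
\subsection{Proof of Proposition~\ref{prop:packing}}\label{app:packing}
For fixed $i$ and $t_{-i}$, \eqref{eq:auction} is a nonnegative combination of members of $\mathcal C_i$, so it lies in $\mathcal C_i$. The total allocation of item $j$ at $t$ is the load of $(t,j)$, and the revenue is $\sum_ew_ey_e$. Conversely, take a dominant-strategy auction and apply the catalog property for every $i$ and $t_{-i}$. This gives a $y\ge0$ with the same allocations and no smaller payments. Hence $\val=\OPT$.

\paragraph{One Item.}
Let the values of bidder $i$ be $v_1<v_2<\cdots$. Let $G_i$ consist of the posted prices $v_l$, under which the types of value at least $v_l$ receive the item and pay $v_l$. Take $(x,p)\in\mathcal C_i$, write $x_l,p_l$ for the outcome of $v_l$, and put $x_0=p_0=0$. Adding the two incentive constraints between consecutive types gives $x_l\ge x_{l-1}$. The downward constraint, or individual rationality when $l=1$, gives $p_l\le p_{l-1}+v_l(x_l-x_{l-1})$. So placing weight $x_l-x_{l-1}$ on the price $v_l$ reproduces $x$ and charges at least $p$. Each offer uses at most $k$ resources, each with coefficient $1$, and each resource is used by at most $nk$ offers.

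\paragraph{Several Items.}
Write $\mathcal C_i=\{\xi\ge0:M\xi\ge0\}$. The matrix $M$ has at most $k^2$ rows and at most $k(m+1)$ columns, and its entries are integers of absolute value at most $H$, where $H\ge 1$. The cone is pointed, so its extreme rays generate it. By individual rationality, each ray has a nonzero allocation. Scale each ray so that its largest allocation entry is $1$, and let $G_i$ be the resulting set.

Suppose a ray has $\nu$ nonzero entries. The rows of $M$ that are tight at the ray, restricted to its support, have rank $\nu-1$. Thus $\nu\le k^2+1$, and the nonzero entries span the kernel of a $(\nu-1)\times\nu$ submatrix of full row rank. By Cramer's rule they are proportional to nonzero integers of absolute value at most $(k^2H)^{k^2}$. This gives $d$ and $\kappa$. There are $(km)^{O(k^2)}$ submatrices of this shape. Enumerating those of full row rank, and keeping the kernel vectors that lie in $\mathcal C_i$, lists $G_i$. Each resource is used by at most $\sum_i|G_i|\le n(km)^{O(k^2)}$ offers. \qed

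\section{Omitted Proofs in Section~\ref{sec:comp}}
\subsection{Proof of Lemma~\ref{lem:weights}}\label{app:weights}
Let $\Gamma=2d\kappa/\delta$ and $J=1/\delta$. Draw $\sigma$ uniformly from $\{0,\dots,J-1\}$. For each integer $\omega$, let $W_\omega=\Gamma^{\sigma+\omega J}$. \emph{Window} $\omega$ consists of the offers with $\Gamma W_{\omega-1}\le w_e<W_\omega$. An offer lies in no window with probability $\delta$, and in that case we set it to zero.

Treat each window as a separate program in which every resource has capacity $1$. The substitution $y_e'=y_ew_e/(\Gamma W_{\omega-1})$ turns it into a unit program with parameters $(d,D,K)$. Solve these programs and let $\bar y$ collect the solutions, in the original variables. An optimal solution of the whole program is feasible in each window, so
\[
\E\sum_ew_e\bar y_e\ge(1-\delta)\alpha\,\val .
\]

Let $Q_{r,\omega}$ be the load that $\bar y$ puts on $r$ through the windows $\omega'>\omega$. For $e$ in window $\omega$, output
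\[
y_e=\bar y_e\Big(1-\sum_{r\sim e}Q_{r,\omega}\Big)_+ .
\]
This depends on at most $dD+1$ coordinates of $\bar y$. A local query to a window is answered by filtering offers by weight.

\paragraph{Feasibility.}
Fix $r$ and add the windows from heaviest to lightest. We show by induction that the load under $y$ is at most $\min\{1,Q\}$, where $Q$ is the load so far under $\bar y$. Suppose the next window has load $L\le1$ under $\bar y$. Under $y$ it adds at most $L(1-Q)_+$. If $Q\ge1$, it adds nothing. Otherwise the new load is at most $Q+L(1-Q)\le\min\{1,Q+L\}$.

\paragraph{Value.}
The offers of window $\omega$ that use $r$ have total mass at most $\kappa$ under $\bar y$, and so total value at most $\kappa W_\omega$. For an offer $e'$ in window $\omega'$, we have $\sum_{\omega<\omega'}W_\omega\le2W_{\omega'-1}\le2w_{e'}/\Gamma$. Therefore
\[
\sum_ew_e(\bar y_e-y_e)\le\sum_r\sum_\omega\kappa W_\omega Q_{r,\omega}\le\sum_{e'}\sum_{r\sim e'}a_{re'}\bar y_{e'}\,\frac{2\kappa w_{e'}}\Gamma\le\delta\sum_{e'}w_{e'}\bar y_{e'} .
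\]
The expected value of $y$ is thus at least $(1-\delta)^2\alpha\,\val$. \qed

\paragraph{A Weaker Oracle.}
Suppose the oracle returns only the distribution of two bidders given the types of all the others, or reports that the condition has probability zero. This determines which offers have positive weight. It also determines $w_e/w_{e'}$ whenever $e=(i,t_{-i},g)$ and $e'=(i',t_{-i'},g')$ for a common profile $t$. The auction can therefore compute every weight that it needs, up to one common factor that depends on the reports. Draw $\sigma$ uniformly from the real interval $[0,J)$. The proof above is unchanged, and the law of $y$ is now invariant under a common rescaling of the weights. The expected outcome at every profile is then the same as with the true weights. So Theorem~\ref{thm:auction} holds for this oracle too, if real arithmetic, including powers and logarithms, has unit cost.

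\subsection{Proofs of Corollaries~\ref{cor:idv} and~\ref{cor:margin}}\label{app:cor}
For Corollary~\ref{cor:idv}, fix $i$ and $t_{-i}$. The ex-post constraints define the cone $\mathcal C_i$ with the values $v_i(\cdot,t_{-i})$. We compute its catalog, as in Appendix~\ref{app:packing}, when it is first needed. The parameters do not change, and the proof of Theorem~\ref{thm:auction} applies. For welfare, replace $p^g(\theta)$ by $v_i(\theta,t_{-i})\cdot x^g(\theta)$ in the definition of $w_e$. Catalogs reproduce allocations exactly, so the value of the program is the optimal welfare of an ex-post truthful auction. \qed

\medskip
For Corollary~\ref{cor:margin}, consider the following auction. For each bidder $i$ and each positive $v\in T_i$, with probability $1/(nk)$ it offers the item to $i$ alone at price $v-1/2$, and sells if her report is at least $v$. A bidder with value $v$ who reports $v'\ne v$ gains nothing at any price. At the price $\max\{v,v'\}-1/2$ she loses at least $1/2$. So each misreport loses at least $1/(2nk)$. Run this auction with probability $\epsilon$, and the auction of Theorem~\ref{thm:auction} otherwise. Each misreport then loses at least $\epsilon/(2nk)$, and the revenue is at least $(1-\epsilon)^2\OPT$. \qed

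\end{document}
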